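\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\bd}{\partial}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cV}{{\cal V}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\title{The magnetic ground state energy determines\\ a plane domain with at least two holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega$ be a bounded, finitely connected plane domain with at least two holes, each threaded by an Aharonov-Bohm flux. We prove that the lowest eigenvalue of the magnetic Laplacian, known as a function of the fluxes near zero, determines $\Omega$ up to a Euclidean isometry. This holds for the Dirichlet condition without any regularity of the boundary, and for the Neumann condition on Lipschitz domains. The main step is an irreducibility theorem for the set of complex fluxes at which zero is an eigenvalue. We obtain it by comparing this set, at infinity, with the theta divisor of the double of $\Omega$.
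\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded connected open subset of the plane. We assume that its complement has finitely many components, none of them a point. The bounded components are the \emph{holes} of $\Omega$, and we number them from $1$ to $b$. To a smooth real closed $1$-form $A$ on $\Omega$ one associates the differential $d^Au=du-iuA$ and the \emph{magnetic Laplacian}
$$
\Delta_A=(d^A)^{\star}d^A .
$$
The magnetic field $dA$ is zero, but the lowest eigenvalue $\lambda_1$ of $\Delta_A$ still depends on the fluxes of $A$ through the holes. This is the Aharonov-Bohm effect.

The dependence of $\lambda_1$ on the fluxes was studied in [HHHO]. Colbois and Savo [CS1] bounded it from above and, for cylinders and annuli, from below, in terms of the fluxes and of the geometry; see [CS2] for several holes. These estimates lead to the question of how much of the geometry is encoded in $\lambda_1$.

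The closest earlier result is due to Colbois, Provenzano and Savo [CPS]. They prove that, on a closed orientable surface of positive genus, the ground state energies of small closed potentials determine the area and the conformal class, and they ask whether their data determine the metric. Their proof applies the Torelli theorem to the Hessian of $\lambda_1$ at $A=0$, and so recovers finitely many parameters. A related inverse problem for the winding of Brownian motion appears in [Ba]. In [Rue], planar $3$-connected quantum graphs are recovered from all eigenvalues at all fluxes. For the recovery of the potential when the metric is known, see [DF].

For plane domains, the background is the question of Kac [Kac]. The spectrum of the usual Laplacian does not determine a domain [GWW], and uniqueness theorems such as [Ze] and [HZ] concern special classes (analytic domains with a symmetry, ellipses of small eccentricity).

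We show that, as soon as there are two holes, \emph{the first eigenvalue alone determines the domain}. Section \ref{prelim} fixes the notation, Section \ref{result} contains the statement, and Section \ref{complex} presents the irreducibility theorem on which it rests.

\subsection{Preliminary facts and notation}\label{prelim}

The flux vector $\Phi\in\R^b$ of $A$ is given by $\Phi_j=\frac1{2\pi}\oint A$, the integral being taken counterclockwise around the $j$-th hole. We set
$$
\lambda_1(\Omega,\Phi)=\inf_{u\ne0}\frac{\int_\Omega|d^Au|^2}{\int_\Omega|u|^2},
$$
and treat two boundary conditions at the same time.

\begin{itemize}
\item In the \emph{Dirichlet case}, $u$ runs over $C_c^\infty(\Omega,\C)$, and we put $\varepsilon=-1$.
\item In the \emph{Neumann case}, $\Omega$ is assumed to be Lipschitz, $u$ runs over $C^\infty(\Omega,\C)\cap L^2(\Omega)$, and we put $\varepsilon=1$.
\end{itemize}

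By gauge invariance the infimum depends only on $\Phi$, and by complex conjugation it is even in $\Phi$.

\subsection{The main result}\label{result}

\begin{thm}\label{main}
Let $\Omega$ and $\Omega'$ be plane domains as above, with $b\ge2$ holes. In either the Dirichlet or the Neumann case, the following statements are equivalent:

a) $\lambda_1(\Omega,\Phi)=\lambda_1(\Omega',\Phi)$ for all $\Phi$ in a neighborhood of $0$ in $\R^b$;

b) there is an isometry of the plane which maps $\Omega$ onto $\Omega'$ and respects the numbering of the holes.
\end{thm}

Some comments are in order.

\begin{enumerate}
\item No symmetry, convexity or genericity is assumed, and $\Omega'$ need not be close to $\Omega$. Polygons are allowed, and in the Dirichlet case so are slits and fractal boundaries.

\item Since $\lambda_1(\Omega,\cdot)$ is analytic near $0$, its Taylor series at $0$ determines $\Omega$. So does the countable family of its values at small rational fluxes.

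\item The conformal class of $\Omega$ depends on $3b-3$ parameters, while each class contains an infinite-dimensional family of shapes. Thus no finite number of Taylor coefficients can suffice.

\item We do not know whether the theorem holds for $b=1$. Its analogue for Riemannian cylinders is false: by the equality case in [CS1], product cylinders with the same circumference and different heights have the same Neumann ground state energy at every flux.
\end{enumerate}

\subsection{Complex fluxes}\label{complex}

By the theorem of Koebe there are a compact domain $D$, bounded by an outer circle $\Gamma_0$ and inner circles $\Gamma_1,\dots,\Gamma_b$, and a conformal map $F$ from its interior $D^\circ$ onto $\Omega$, such that $\Gamma_j$ corresponds to the $j$-th hole. Let $\tilde D$ be the universal cover of $D$.

For $a\in\C^b$, let $\cN(a)$ be the space of harmonic functions on $\tilde D$ which satisfy the chosen boundary condition and have \emph{multiplier} $e^a$, that is, are multiplied by $e^{a_j}$ after one turn around $\Gamma_j$. Put
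$$
Z=\{a\in\C^b:\cN(a)\ne0\},\qquad \cL=2\pi i\Z^b .
$$
With $a=-2\pi i\Phi$, this is the set of complex fluxes for which $0$ is an eigenvalue. It is an analytic hypersurface, invariant under $\cL$ and under $a\mapsto-a$.

\begin{thm}\label{irred}
Let $b\ge2$. If $W$ is a nonempty union of irreducible components of $Z$, invariant under $\cL$ and under $a\mapsto-a$, then $W=Z$.
\end{thm}

Theorem \ref{main} is deduced as follows. The ground state energy gives a small piece of $Z$, hence all of $Z$. In a suitable direction at infinity, $Z$ converges to the theta divisor of the double of $D$, and this gives the conformal class. Next, $Z$ contains a lattice of points at which the solutions are explicit. At many of these points the data yield a Fourier coefficient of the area measure $|F'|^2dx\,dy$, and these coefficients determine $\Omega$.

The idea of proving irreducibility by looking at infinity comes from the theory of periodic operators, see [KT]. The algebraicity criterion of Section \ref{proofirred} is a variant of the one of Rudin [Ru]. Stationary phase at the zeros of a holomorphic differential was introduced in inverse problems by Bukhgeim [Bu], see also [GT]. We use freely the basic facts on analytic sets found in [Ch].

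\section{The conformal model and its double}

From now on $b\ge2$.

\subsection{The operator with complex potential}

We identify $\R^b$ with the space of real $1$-forms $q$ on $D$ which are closed, co-closed and have zero normal component on $\bd D$, by means of the periods $q_j=\oint_{\Gamma_j}q$. Complex forms of this kind are identified with $\C^b$.

Let $\mu=|F'|^2dx\,dy$. Let $\cV=H^1_0(D^\circ)$ in the Dirichlet case and $\cV=H^1(D^\circ)$ in the Neumann case. The Dirichlet integral is conformally invariant, so $F$ identifies $\cV$ with the corresponding space on $\Omega$. (In the Neumann case we use that, on a Lipschitz domain, a function with square integrable gradient is square integrable.) In particular $\cV$ embeds compactly in $L^2(\mu)$. For $a\in\C^b$ consider the complex bilinear form
$$
Q_a(u,v)=\int_D\langle du+ua,\,dv-va\rangle\,dx\,dy,\qquad u,v\in\cV,
$$
and the operator $P_a$ in $L^2(\mu)$ defined by $\int(P_au)v\,\mu=Q_a(u,v)$. Note that $Q_a$ does not depend on $\mu$.

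\begin{prop}\label{basic}
a) $P_a$ is a holomorphic family with compact resolvent, and its transpose is $P_{-a}$. The map $u\mapsto e^{\int a}u$ is an isomorphism from $\ker P_a$ onto $\cN(a)$. The set $Z$ is an analytic hypersurface, invariant under $\cL$ and $a\mapsto -a$.

b) For $a\in\R^b$, $P_a$ has a smallest real eigenvalue $\lambda(a)$, which is algebraically simple. The function $\lambda$ is even and real analytic on $\R^b$. Its holomorphic extension near $0$ satisfies $\lambda(-2\pi i\Phi)=\lambda_1(\Omega,\Phi)$.
\end{prop}

\begin{proof}
a) As $\mu$ has positive density, the Rellich theorem gives, for each $\delta>0$,
$$
\int_D|u|^2dx\,dy\le\delta\int_D|du|^2dx\,dy+C_\delta\int_D|u|^2\mu .
$$
Hence $P_a$ is a holomorphic family of type (B), see [Kat, VII.4]. The next two assertions follow from $Q_a(u,v)=Q_{-a}(v,u)$ and $d(e^{\int a}u)=e^{\int a}(du+ua)$. By analytic Fredholm theory, $Z=-Z$ and $Z$ is locally the zero set of one holomorphic function. It is not all of $\C^b$, since $d^Au=0$ has no nonzero solution if the fluxes are real and not all integers. Invariance under $\cL$ is clear.

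b) Let $a$ be real and $k$ large. The form $Q_a(u,v)+k\int uv\,\mu$ is coercive. Testing with the negative part shows that $(P_a+k)^{-1}$ preserves positivity, and it improves positivity by the strong maximum principle. By the Krein-Rutman theorem for irreducible compact operators [MN, \S4.2], its spectral radius is a positive, algebraically simple eigenvalue $(\lambda(a)+k)^{-1}$. It depends continuously on $a$, hence analytically, and it is unchanged by transposition. Finally $Q_{-iA}(u,\bar u)=\int|d^Au|^2$ for real $A$, which gives the last assertion.
\end{proof}

\subsection{The double}\label{double}

Let $X$ be the Schottky double of $D$. It is a compact Riemann surface of genus $b$, with an anticonformal involution $\kappa$ whose fixed set is $\bd D$. We write $K$ for its canonical bundle.

Let $q\in\R^b$. The form $\star q$ vanishes along $\bd D$, so $\star q=dh_q$, where $h_q$ is harmonic, constant on each $\Gamma_j$, and zero on $\Gamma_0$. Let $\varphi_q$ be the primitive of $q$ on $\tilde D$ vanishing at a fixed base point, and put
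$$
w_q=\varphi_q+ih_q,\qquad\omega_q=dw_q .
$$
Then $\omega_q$ extends to a holomorphic form on $X$ with $\kappa^*\omega_q=\bar\omega_q$. Every holomorphic form with this symmetry arises in this way; we call such forms \emph{real}. We will often use the following count.

\begin{itemize}
\item For $q\ne0$, $\omega_q$ has $2b-2$ zeros, with multiplicity. The zeros off $\bd D$ come in pairs $z,\kappa z$, and each $\Gamma_j$ carries an even number of zeros. If $q_j=0$, then $\omega_q$ changes sign along $\Gamma_j$, so it has at least two zeros there.
\end{itemize}

A zero in $D^\circ$ will be called \emph{interior}. Define the lattices
$$
\cM=\{p\in\R^b:\ h_p\in\pi\Z\ \text{on}\ \bd D\},\qquad\Lambda=\cL\oplus\cM .
$$
For $p\in\cM$, the holomorphic function $e^{w_p}$ is real on the boundary. Therefore $\re e^{w_p}$ satisfies the Neumann condition and $\im e^{w_p}$ the Dirichlet condition. So $\cM\setminus\{0\}\subset Z$, and
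\begin{equation}\label{explicit}
\cos h_p\ \ \text{(Neumann)},\qquad\sin h_p\ \ \text{(Dirichlet)}
\end{equation}
belongs to $\ker P_p$ and to $\ker P_{-p}$.

Let $L_a$ be the pull-back, by the folding map $X\to D$, of the flat line bundle with multiplier $e^a$. Let $\cF(a)$ be the space of closed and co-closed complex $1$-forms on $\tilde D$ with multiplier $e^a$ whose normal component (Neumann) or tangential component (Dirichlet) vanishes on the boundary. Thus $d\cN(a)\subset\cF(a)$.

\begin{lemma}\label{jac}
a) The map $a\mapsto L_a$ induces an isomorphism $\C^b/\Lambda\to{\rm Pic}^0(X)$.

b) There is an isomorphism $\beta\mapsto\hat\beta$ from $\cF(a)$ onto $H^0(K\otimes L_a)$, with $\hat\beta=\beta^{1,0}$ on $D$ and $\hat\beta=\varepsilon\kappa^*\beta^{0,1}$ on $\kappa D$.

c) For $p\in\cM$, the map $T_p\beta=e^{w_p}\beta^{1,0}+e^{\bar w_p}\beta^{0,1}$ is an isomorphism from $\cF(a)$ onto $\cF(a+p)$.
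\end{lemma}

\begin{proof}
a) The pull-back of a real $q$ to $X$ is $\re\omega_q$, whose $(0,1)$-part is $\bar\omega_q/2$. This gives a complex linear isomorphism $\C^b\to H^{0,1}(X)$, so the map is a covering. The bundle $L_a$ is holomorphically trivial if and only if some holomorphic form has the same periods as the pull-back of $a$, modulo $2\pi i$. On $D$, a holomorphic form on $X$ is written $c+i\star c$ with $c\in\C^b$. The circles $\Gamma_j$ give the condition $a-c\in\cL$. The doubles of arcs from $\Gamma_0$ to $\Gamma_j$ give $2ih_c|_{\Gamma_j}\in2\pi i\Z$, that is, $c\in\cM$.

b) A form $\beta$ is closed and co-closed if and only if $\beta^{1,0}$ is holomorphic and $\beta^{0,1}$ is antiholomorphic. Take a coordinate $\zeta$ which is real on the boundary. By reflection, the boundary condition means that
\begin{equation}\label{local}
\beta=\psi(\zeta)\,d\zeta+\varepsilon\psi(\bar\zeta)\,d\bar\zeta
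\end{equation}
with $\psi$ holomorphic across the real axis. This proves b). It also proves c), because $e^{w_p}$ is real on the boundary and has multiplier $e^p$.
\end{proof}

By the Riemann-Roch theorem, $\dim\cF(a)=b$ for $a\in\Lambda$, and the spaces $\cF(a)$ form a holomorphic vector bundle $\cF$ of rank $b-1$ over $\C^b\setminus\Lambda$.

\subsection{The theta divisor}

For an effective divisor $S$ of degree $b-1$ on $X$, put
$$
\Theta_S=\{a\in\C^b:\ H^0(K\otimes L_a(-S))\ne0\}.
$$
This is the inverse image in $\C^b$ of a translate of the theta divisor, and it contains $\Lambda$. We need the following classical facts, see [ACGH, Chapters I and IV].

\medskip
{\bf F1.} {\it $\Theta_S$ is the zero set of an entire function $\theta$ such that $|\theta|^2e^{-\rho}$ is $\Lambda$-periodic, for a strictly plurisubharmonic real quadratic polynomial $\rho$. The translations preserving $\Theta_S$ are exactly those of $\Lambda$.}

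\medskip
{\bf F2.} {\it Let $S=z_1+\dots+z_{b-1}$ with distinct points, and let $(\beta_k)$ be a local holomorphic frame of $\cF$. Then $\det(\hat\beta_k(z_j))$ is a reduced local equation of $\Theta_S$.}

\medskip
{\bf F3.} {\it $\Theta_S$ is irreducible.} Indeed it is the image of the covering of $X^{b-1}$ induced by $\C^b\to\C^b/\Lambda$. This covering is connected, because the Abel map sends $\pi_1(X)$ onto $\Lambda$.

\medskip
{\bf F4.} {\it $\Theta_S$ meets every complex affine line.} If $\theta$ had no zero on a line, then by F1 it would be the exponential of a polynomial there. So $\log(|\theta|^2e^{-\rho})$ would be a nonconstant polynomial on the line, and would tend to $\pm\infty$ along some ray. But a ray in the torus $\C^b/\Lambda$ returns arbitrarily close to its starting point at arbitrarily large times.

\section{The set $Z$ at infinity}\label{infinity}

In this section we fix $q\in\R^b\setminus\{0\}$ and sequences $p_n\in\cM$, $\tau_n\to\infty$ with
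$$
p_n/\tau_n\to q .
$$
We call $\beta\in\cF(a)$ \emph{$n$-exact} if $T_{p_n}\beta=dU$ for some $U\in\cN(a+p_n)$. For $a$ bounded and $n$ large, $\cN(a+p_n)$ contains no nonzero constant. Hence the $n$-exact forms in $\cF(a)$ make up a space isomorphic to $\cN(a+p_n)$.

We show that, in the limit, $n$-exact forms satisfy linear conditions at the zeros of $\omega_q$. All estimates and limits are uniform on compact subsets of the bundle $\cF$ and of the space $\cF(0)$. Each zero of $\omega_q$ is lifted to $\tilde D$ once and for all.

\subsection{A pointwise estimate}

\begin{lemma}\label{descent}
Let $x_n\to x$ in $\tilde D$ and let $\delta>0$. For large $n$ there are linear functionals $V_n$ on $\cF(a)$, holomorphic in $a$, such that
$$
V_n(\beta)=O\big(e^{\tau_n(\varphi_q(x)+\delta)}\big),
$$
and $V_n(\beta)=U(x_n)$ whenever $T_{p_n}\beta=dU$ with $U\in\cN(a+p_n)$.
\end{lemma}

\begin{proof}
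The function $\varphi_q$ has no local minimum on $\tilde D$, boundary included, since it extends harmonically by even reflection. Choose $r>0$ such that $\varphi_q$ oscillates by less than $\delta/2$ on intrinsic balls of radius $r$. By compactness of $D$, there is $\eta>0$ such that each of these balls contains a point where $\varphi_q$ is smaller than at the center by at least $\eta$. Iterating, we can join $x$ to points $y$ with $\varphi_q(y)$ arbitrarily negative, inside the set $\{\varphi_q<\varphi_q(x)+\delta/2\}$.

Every point of $D$ is the base of a loop of bounded length with $\oint q<0$. If $\varphi_q(y)$ is negative enough, the lift $c$ of such a loop starting at $y$ also stays in that set. Fix $y$ and $c$. Let $c_n$ be the path from $x$ to $y$, preceded by a short arc from $x_n$ to $x$. The multiplier $\chi_n=\exp\int_c(a+p_n)$ tends to $0$, and $\int_cdU=(\chi_n-1)U(y)$. So we can take
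$$
V_n(\beta)=\frac1{\chi_n-1}\int_cT_{p_n}\beta-\int_{c_n}T_{p_n}\beta .
$$
The estimate holds because $|e^{w_{p_n}}|=e^{\tau_n(\varphi_q+o(1))}$ on compact sets.
\end{proof}

\subsection{Simple zeros}

A zero of $\omega_q$ of odd order on $\bd D$ is a local extremum of $\varphi_q$ along the boundary. We call it \emph{active} if it is a maximum in the Neumann case, or a minimum in the Dirichlet case.

At a simple interior zero $z$, let $\xi$ be a unit vector in a direction of steepest descent of $\varphi_q$. For $|t|=1$ put
$$
\ell_t(\beta)=t\,\beta^{1,0}(\xi)+\bar t\,\beta^{0,1}(\xi).
$$
This is a linear combination of $\hat\beta(z)$ and $\hat\beta(\kappa z)$, with both coefficients nonzero.

\begin{lemma}\label{saddle}
Let $z$ be a simple zero of $\omega_q$, either active or interior, and let $z_n\to z$ be the nearby zero of $\omega_{p_n}$. If $z$ is interior, assume that $e^{ih_{p_n}(z_n)}\to t$. Then there are linear functionals on $\cF(a)$, holomorphic in $a$ and vanishing on the $n$-exact forms, which converge to $\beta\mapsto\hat\beta(z)$ if $z$ is active, and to $\ell_t$ if $z$ is interior.
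\end{lemma}

\begin{proof}
If $z\in\bd D$, then $z_n\in\bd D$ by symmetry. Near $z$ there is a convergent sequence of holomorphic coordinates $\zeta_n$ such that
$$
w_{p_n}=w_{p_n}(z_n)-\tau_n\zeta_n^2 .
$$
Let $\gamma_n$ be the arc $\zeta_n=s\in[-s_0,s_0]$, with $s_0$ small. At a boundary maximum it lies in the boundary. At a boundary minimum it is orthogonal to the boundary, and we keep only the half contained in $D$. This happens only in the Dirichlet case, where $U(z_n)=0$.

Consider the expression
$$
\int_{\gamma_n}T_{p_n}\beta-U(\text{end of }\gamma_n)+U(\text{start of }\gamma_n).
$$
Replace the values of $U$ at $s=\pm s_0$ by the functionals of Lemma \ref{descent}, with $\delta=s_0^2/2$, and the value at an endpoint $z_n$ by $0$. We get a functional which vanishes on $n$-exact forms. Divide it by $e^{\varphi_{p_n}(z_n)}\int_{\gamma_n}e^{-\tau_ns^2}ds$. The endpoint terms tend to zero. What remains is the average of
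$$
t_n\beta^{1,0}(\gamma_n')+\bar t_n\beta^{0,1}(\gamma_n'),\qquad t_n=e^{ih_{p_n}(z_n)},
$$
for a probability measure which concentrates at $z$.

At an interior zero, the limit is a nonzero multiple of $\ell_t$. At an active zero we have $t_n=\pm1$. After division by $t_n$, the limit is a nonzero multiple of the tangential (Neumann) or normal (Dirichlet) component of $\beta$ at $z$. By \eqref{local}, this is a nonzero multiple of $\hat\beta(z)$.
\end{proof}

\subsection{Multiple zeros on the boundary}

For a zero $z\in\bd D$ of $\omega_q$ of order $m$, put $r(z)=m/2$ if $m$ is even. If $m$ is odd, put $r(z)=(m+1)/2$ if $z$ is active and $r(z)=(m-1)/2$ otherwise. Let
$$
S(q)=\sum_{z\in\bd D}r(z)\,z .
$$
Maxima and minima alternate on each circle, so the degree of $S(q)$ is half the number of boundary zeros. That is,
\begin{equation}\label{degree}
\deg S(q)=b-1-(\text{number of interior zeros of }\omega_q).
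\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{multiple}
Assume that $p_n-\tau_nq$ is bounded. Let $a_n\to a\notin\Lambda$, and let $\beta_n\in\cF(a_n)$ be $n$-exact forms converging to $\beta\in\cF(a)$. Then $\hat\beta$ vanishes on the divisor $S(q)$.
\end{lemma}

\section{Irreducibility}

Put $e=(1,0,\dots,0)$ and $\Pi=\{q\in\R^b:q_j=0\ \text{for}\ j\ge3\}$.

\subsection{There is no algebraic component}

\begin{prop}\label{noalg}
Let $R(a)=\sum_{k\in\Z^b}c_k\exp(k\cdot a)$ be a finite sum in which at least two different values of $k_1$ occur. Then the zero set of $R$ is not contained in $Z$.
\end{prop}

\begin{proof}
Suppose that it is.

\medskip
{\bf Step 1.} {\it A hyperplane at infinity.} There is $q\in\Pi\setminus\{0\}$ such that $k\cdot q$ attains its maximum over the Newton polytope of $R$ on a face of positive dimension. Otherwise the maximizing vertex would be locally constant on the connected set $\Pi\setminus\{0\}$, whereas it is different for $e$ and $-e$. Choose $q'\in\R^b$ such that, on this face, $k\cdot q'$ is maximal exactly on an edge.

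Let $R_1$ and $R_2$ be the parts of $R$ which correspond to the face and to the edge. After multiplication by constants, $R(\cdot+\tau q)\to R_1$ as $\tau\to\infty$, and $R_1(\cdot+sq')\to R_2$ as $s\to\infty$. The zero set of $R_2$ contains a complex affine hyperplane $\cH$, which is parallel to $q$ because the edge is orthogonal to $q$.

The form $\omega_q$ has at least two zeros on each of $\Gamma_3,\dots,\Gamma_b$. So it has either no interior zero, or a single simple one $z$. Write $S=S(q)$. For $|t|=1$, let $\Sigma_t$ be the set of $a$ for which there is a nonzero $\beta\in\cF(a)$ such that $\hat\beta$ vanishes on $S$ and, if $z$ exists, $\ell_t(\beta)=0$. By \eqref{degree} these are $b-1$ conditions, so $\Lambda\subset\Sigma_t$. It follows that the relation $a\in\Sigma_t$ is closed in $(a,t)$.

Fix $s$, and write $nq+sq'=p_n+v_n$ with $p_n\in\cM$ and $v_n$ in a fixed compact fundamental domain of $\cM$. Along a subsequence, $v_n\to v(s)$ and the phase in Lemma \ref{saddle} tends to some $t(s)$. If $R_1(a+sq')=0$, the theorem of Hurwitz gives $a_n\to a$ with $a_n+v_n+p_n\in Z$. By Lemmas \ref{saddle} and \ref{multiple}, $a+v(s)\in\Sigma_{t(s)}$. Now let $s\to\infty$ along a sequence for which $v(s)$ and $t(s)$ converge, and use the theorem of Hurwitz again. After translating $\cH$, we obtain
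$$
\cH\subset\Sigma_t\quad\text{for some }t .
$$

If there is no interior zero, then $\Sigma_t=\Theta_S$. By F3 we get $\Theta_S=\cH$, which contradicts F1. So $z$ exists and $\deg S=b-2$.

\medskip
{\bf Step 2.} {\it Intersection with a theta divisor.} By F4, the analytic set $Y=\cH\cap\Theta_{S+z}$ is nonempty, so it has dimension at least $b-2$. Let $a\in Y$. If $H^0(K\otimes L_a(-S))$ has dimension at least $2$, then $L_a^{-1}(S)$ has a nonzero section, by Riemann-Roch. If it has dimension $1$, its generator vanishes at $z$ and is annihilated by $\ell_t$, so it also vanishes at $\kappa z$. Thus one of the two bundles
\begin{equation}\label{two}
L_a^{-1}(S),\qquad K\otimes L_a(-S-z-\kappa z),
\end{equation}
both of degree $b-2$, has a nonzero section.

\medskip
{\bf Step 3.} {\it The case $b\ge3$.} Let ${\cal A}:\tilde X\to\C^b$ be the lift of the Abel map to the universal cover of $X$. By Step 2, $Y$ is covered by the images of two maps $\tilde X^{b-2}\to\C^b$ of the form $(x_i)\mapsto{\rm const}\pm\sum{\cal A}(x_i)$. The curve ${\cal A}(\tilde X)$ lies in no affine hyperplane. So the inverse image of $\cH$ under either map has dimension at most $b-3$. This is incompatible with $\dim Y\ge b-2$.

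\medskip
{\bf Step 4.} {\it The case $b=2$.} Now $S=0$ and $z+\kappa z$ is a canonical divisor. A bundle of degree zero with a nonzero section is trivial, so \eqref{two} gives $Y\subset\Lambda$. Translating by a point of $Y$, we get
\begin{equation}\label{line}
\C q\cap\Theta_z\subset\Lambda .
\end{equation}
Identify $\C^2=H^{0,1}(X)$ with the dual of $H^0(K)$, so that $\Lambda$ is the period lattice. Then $\Theta_z$ consists of the functionals $\int_{\kappa z}^x$, over all paths starting at $\kappa z$. Let $\alpha\ne0$ be a holomorphic form annihilated by $q$. Since $\int_X\omega_q\wedge\bar\omega_q\ne0$, $\alpha$ is not a multiple of $\omega_q$, and hence $\alpha(\kappa z)\ne0$.

Let $\Lambda_\alpha\subset\C$ be the group of periods of $\alpha$. By \eqref{line} and the injectivity of the Abel map, $\int_{\kappa z}^x\alpha\in\Lambda_\alpha$ only for $x=\kappa z$. As this integral is a local coordinate at $\kappa z$, the group $\Lambda_\alpha$ is discrete. We obtain a holomorphic map $X\to\C/\Lambda_\alpha$ for which $0$ has exactly one preimage, which is simple. So the map is an isomorphism, which is impossible in genus $2$.
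\end{proof}

\subsection{Proof of Theorem \ref{irred}}\label{proofirred}

We say that closed sets $W_n\subset\C^b$ \emph{converge} to $W_\infty$ if every point of $W_\infty$ is a limit of points of $W_n$, and every cluster point of such a sequence lies in $W_\infty$. Every sequence of closed sets has a convergent subsequence.

Let $\cU$ be the open cone of those $q$ for which $\omega_q$ changes sign on each of $\Gamma_2,\dots,\Gamma_b$. It contains $e$. For $q\in\cU$, all zeros of $\omega_q$ are simple and lie on these circles, and $S(q)$ consists of $b-1$ distinct active points. Let $W$ be as in the theorem.

\medskip
{\bf Step 1.} {\it There are $a_n\in W$ and $\tau_n\to\infty$ such that $\re a_n/\tau_n\to e$.}

Suppose not. Since $W=-W$, there is $C$ such that
$$
|\re a_1|\le C\Big(1+\sum_{j\ge2}|\re a_j|\Big)\quad\text{for all }a\in W .
$$
In the variables $\chi_j=\exp a_j$, the hypersurface $W/\cL\subset(\C^*)^b$ then projects properly to the last $b-1$ coordinates. So it is a finite branched covering of $(\C^*)^{b-1}$, and it is the zero set of a monic polynomial in $\chi_1$. The coefficients are symmetric functions of the points of the fiber. They are holomorphic on $(\C^*)^{b-1}$ and have polynomial growth by the above inequality, so they are Laurent polynomials. The constant term is not zero. This contradicts Proposition \ref{noalg}.

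\medskip
{\bf Step 2.} {\it Let $p_n\in\cM$ and $\tau_n\to\infty$ satisfy $p_n/\tau_n\to q\in\cU$. If ${\rm dist}(p_n,W)$ is bounded, then $W-p_n$ converges to $\Theta=\Theta_{S(q)}$.}

Apply the $b-1$ functionals of Lemma \ref{saddle} to a local frame of $\cF$, and take the determinant. Locally on $\C^b\setminus\Lambda$ we obtain holomorphic functions $d_n$ such that
$$
Z-p_n\subset\{d_n=0\},\qquad d_n\to d,
$$
where $d$ is a reduced equation of $\Theta$, by F2. Hence any subsequential limit $W_\infty$ of $W-p_n$ is a nonempty subset of $\Theta$.

As $b\ge2$, all connected components of $W$ are unbounded. So $W_\infty$ meets every sphere centered at one of its points, and it contains a point outside $\Lambda$. Around this point choose a small polydisc $B'\times B''\subset\C^{b-1}\times\C$, in suitable linear coordinates, such that $d\ne0$ on $\overline{B'}\times\bd B''$. For large $n$, the part of $W-p_n$ in the polydisc projects properly to $B'$, hence onto $B'$. The same projection of $W_\infty$ therefore covers $B'$. Consequently $W_\infty$ meets $\Theta_{\rm reg}\setminus\Lambda$.

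Near a point of $\Theta_{\rm reg}\setminus\Lambda$ the differential of $d$ does not vanish. So in a fixed small polydisc, $\{d_n=0\}$ is a connected smooth hypersurface for large $n$, and
\begin{equation}\label{alternative}
\text{in this polydisc, $W-p_n$ is either empty or equal to $\{d_n=0\}$.}
\end{equation}
Thus $W_\infty$ is open and closed in $\Theta_{\rm reg}\setminus\Lambda$. This set is connected and dense in $\Theta$ by F3, so $W_\infty=\Theta$.

\medskip
{\bf Step 3.} {\it If $p_n\in\cM$, $\tau_n\to\infty$ and $p_n/\tau_n\to e$, then ${\rm dist}(p_n,W)$ is bounded.}

Fix $r$ larger than the diameter of a fundamental parallelepiped of $\cL\oplus\cM$. Call $p\in\cM$ \emph{close} if ${\rm dist}(p,W)\le r$. Take a closed ball $B\subset\cU$ centered at $e$, and consider the convex set
$$
C_N=\{\tau q:\ \tau\ge N,\ q\in B\}.
$$
For $N$ large, if $p\in C_N$ is close, then so is every $p'\in\cM$ with $|p'-p|\le3r$. Otherwise we would find a sequence of counterexamples with $p_n'-p_n$ constant. This constant lies in $\Lambda\subset\Theta$, in contradiction with Step 2.

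By Step 1 and $\cL$-invariance, there is a close point at distance more than $r$ from the complement of $C_N$. Any other point of $\cM$ at such a distance is joined to it by a chain in $\cM\cap C_N$ with steps at most $3r$, obtained by rounding points of the segment between them. So it is close too. This applies to $p_n$ for large $n$.

\medskip
{\bf Step 4.} Suppose that $W\ne Z$. The union $W'$ of the other components of $Z$ satisfies the same hypotheses as $W$. By Steps 2 and 3, both $W-p_n$ and $W'-p_n$ converge to $\Theta_{S(e)}$. By \eqref{alternative}, $W$ and $W'$ then contain a common piece of hypersurface. This is impossible, since they have no common component. \qed

\medskip
We record what Steps 2 and 3 give for $W=Z$:
\begin{equation}\label{limit}
Z-p_n\to\Theta_{S(e)}\quad\text{whenever }p_n\in\cM,\ \tau_n\to\infty,\ p_n/\tau_n\to e .
\end{equation}

\section{Proof of Theorem \ref{main}}

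An isometry which respects the numbering either preserves all fluxes or reverses all of them, so b) implies a). Assume a), and mark with a prime the objects attached to $\Omega'$.

\subsection{First step: the conformal class}

By Proposition \ref{basic}, $\lambda=\lambda'$ on $\R^b$, hence on a complex neighborhood of $\R^b$. There is $a_0\in\R^b$ with $\lambda(a_0)=0$. In the Neumann case take $a_0=0$. In the Dirichlet case $\lambda(0)>0$, while $\lambda(p)\le0$ for $p\in\cM\setminus\{0\}$ by \eqref{explicit}. Near $a_0$, both $Z$ and $Z'$ coincide with $\{\lambda=0\}$. So they have a common component, and Theorem \ref{irred} gives
$$
Z=Z' .
$$

Choose $p_n\in\cM$ and $p_n'\in\cM'$ at bounded distance from $ne$. Along a subsequence, $p_n-p_n'$ converges. By \eqref{limit}, the lifted theta divisors of $X$ and $X'$ are translates of each other. By F1, $\Lambda=\Lambda'$, and the identity of $\C^b$ induces an isomorphism of principally polarized Jacobians.

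The Torelli theorem states that such an isomorphism is, up to sign, induced by an isomorphism of the curves [Mi, Theorem 12.1]. So there is a biholomorphism $g:X\to X'$ with $g^*\omega_q'=\pm\omega_q$ for all $q\in\R^b$, the sign being fixed. The map $\kappa'g\kappa$ satisfies the same identities. In genus at least $2$, an automorphism acting trivially on holomorphic forms is the identity; hence $\kappa'g=g\kappa$.

It follows that $g$ maps $D$ onto $D'$ or onto $\kappa'D'$. In the second case replace $g$ by $\kappa'g$. We obtain a conformal or anticonformal map $g:D\to D'$ which acts on $\R^b$ as $\pm{\rm Id}$. In particular $g(\Gamma_j)=\Gamma'_j$ for every $j$.

Recall that $\lambda$ is even. After reflecting $\Omega'$ if necessary, we are therefore in the following situation. There are two conformal maps $F:D^\circ\to\Omega$ and $G:D^\circ\to\Omega'$, respecting the numbering, such that the measures
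$$
\mu=|F'|^2dx\,dy,\qquad\mu'=|G'|^2dx\,dy
$$
define the same function $\lambda$. We put $\nu=\mu-\mu'$.

\subsection{Second step: an orthogonality relation}

Let $Z^\circ$ be the set of $a\in Z$ for which $\ker P_a$ has dimension one. For such $a$, let $u_a$ span $\ker P_a$ and let $u_{-a}$ span $\ker P_{-a}$. These kernels do not depend on the measure.

\begin{lemma}\label{orth}
For all $a\in Z^\circ$ one has $\int_Du_au_{-a}\,\nu=0$.
\end{lemma}

\begin{proof}
Let $\eta$ be a smooth measure with compact support in $D^\circ$. For $c\notin Z$, let $v_c\in\cV$ be the solution of $Q_c(v_c,v)=\int v\,\eta$ for all $v\in\cV$. It does not depend on $\mu$, and $v_c=P_c^{-1}(\eta/\mu)$. Near $a_0$, the only eigenvalue of $P_c$ close to $0$ is the simple eigenvalue $\lambda(c)$. So, if $c$ tends to a point $a\in Z$ near $a_0$, the formula for the spectral projection gives
$$
\lambda(c)\,v_c\to\frac{\int u_{-a}\,\eta}{\int u_au_{-a}\,\mu}\;u_a .
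$$
The left side is the same for $\mu$ and $\mu'$. This proves the lemma near $a_0$.

The set $Z\setminus Z^\circ$ is analytic, and locally on $Z^\circ$ one can choose $u_{\pm a}\in\cV$ holomorphically in $a$. So the relation extends to all points of $Z^\circ$ lying on a component of $Z$ through $a_0$. Up to a constant factor, the product $u_au_{-a}$ is unchanged by $a\mapsto-a$ and by the translations of $\cL$, which are gauge transformations. We conclude by Theorem \ref{irred}.
\end{proof}

Together with \eqref{explicit}, the lemma gives
\begin{equation}\label{fourier}
\int_D(1+\varepsilon\cos2h_p)\,\nu=0\qquad\text{for all }p\in\cM\cap Z^\circ .
\end{equation}

\subsection{Third step: lattice points in $Z^\circ$}

Let $\cO$ be the set of $q\in\R^b$ such that $\omega_q$ is nonzero, changes sign on each of $\Gamma_3,\dots,\Gamma_b$, and has an interior zero. By the count of Section \ref{double}, this zero $z(q)$ is unique, all zeros are simple, and $S(q)$ has one point on each of $\Gamma_3,\dots,\Gamma_b$. The set $\cO$ is an open cone.

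It is not empty. Otherwise, for all $q\in\Pi\setminus\{0\}$, every zero of $\omega_q$ would lie on $\bd D$. The number of zeros on $\Gamma_2$ would then be locally constant on $\Pi\setminus\{0\}$. But this number is $2$ for $q=e$ and $0$ for $q=(0,1,0,\dots,0)$.

For $q\in\cO$ and $|t|=1$, call the pair $(q,t)$ \emph{good} if $\ell_t$ and the $b-2$ evaluations at the points of $S(q)$ are linearly independent on $\cF(0)$. This is an open condition.

\begin{lemma}\label{good}
a) For fixed $q\in\cO$, the pair $(q,t)$ is good except for at most one value of $t^2$.

b) Let $q\in\cO\cap\cM$, $p\in\cM$ and $z=z(q)$, and assume that $(q,e^{ih_p(z)})$ is good. Let $n\to\infty$ through integers such that $e^{inh_q(z)}\to1$. Then $nq+p\in Z^\circ$ for large $n$.
\end{lemma}

\begin{proof}
a) Write $S=S(q)$ and $z=z(q)$. The spaces $H^0(K(-S))$ and $H^0(K(-S-z-\kappa z))$ are spanned by real forms. If the first had dimension at least $3$, it would contain a nonzero real form vanishing at a point of $\Gamma_1$ and at a point of $\Gamma_2$. If the second had dimension at least $2$, it would contain a nonzero real form vanishing at a point of $\Gamma_1$. Since each circle carries an even number of zeros, either form would have at least $2b$ zeros, which is impossible.

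So $H^0(K(-S))$ has dimension $2$, and it contains a form which does not vanish at both $z$ and $\kappa z$. This form is annihilated by $\ell_t$ for at most one value of $t^2$.

b) The interior zero $z_n$ of $\omega_{nq+p}$ satisfies $z_n-z=O(1/n)$, and $z$ is a critical point of $h_q$. So $h_{nq+p}(z_n)=nh_q(z)+h_p(z)+O(1/n)$, and Lemma \ref{saddle} applies with $t=e^{ih_p(z)}$. For large $n$, the $n$-exact forms satisfy $b-1$ independent conditions in the $b$-dimensional space $\cF(0)$. Hence $\dim\cN(nq+p)\le1$, and equality holds by \eqref{explicit}.
\end{proof}

\subsection{Fourth step: stationary phase}

In a local coordinate, the differential of $q\mapsto z(q)$ is $c\mapsto-\omega_c(z)/\omega_q'(z)$, where the prime is now a derivative. It is not zero, since $K$ has no base point. We distinguish two cases.

\medskip
{\bf Case A.} {\it The rank is $2$ at some point of $\cO$.} We put $\Upsilon=D^\circ$ and $\tilde\nu=\nu$.

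\medskip
{\bf Case B.} {\it The rank is $1$ everywhere on $\cO$.} For $z=z(q)$ the space $H^0(K(-z-\kappa z))$ then has dimension $b-1$. By Riemann-Roch, $X$ is hyperelliptic and $\kappa z=\iota z$, where $\iota$ is the hyperelliptic involution. Since $\iota$ is unique, it commutes with $\kappa$. So $\sigma=\iota\kappa$ is an anticonformal involution which fixes every $z(q)$. It preserves $\bd D$, hence $D$. From $\sigma^*\omega_c=-\bar\omega_c$ we get
$$
h_c\circ\sigma=h_c\quad\text{for all }c\in\R^b .
$$
In particular $\sigma$ preserves each $\Gamma_j$. We let $\Upsilon$ be the curve of fixed points of $\sigma$ in $D^\circ$, and we put $\tilde\nu=\nu+\sigma^*\nu$, where $\nu$ is pulled back as a measure.

\medskip
In both cases \eqref{fourier} holds for $\tilde\nu$, and $q\mapsto z(q)$ is a submersion from a nonempty open set $\cO_1\subset\cO$ to $\Upsilon$.

\begin{prop}\label{vanish}
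One has $\tilde\nu=0$.
\end{prop}

\begin{proof}
Suppose not. The density of $\tilde\nu$ is real analytic on $D^\circ$. After shrinking $\cO_1$, we can assume that near each point of $z(\cO_1)$
\begin{equation}\label{order}
\tilde\nu=y^{2m}f(x,y)\,dx\,dy,\qquad f\text{ nowhere zero}.
\end{equation}
In Case A, $m=0$. In Case B, $(x,y)$ are any coordinates in which $\sigma(x,y)=(x,-y)$, and the order is even because $\tilde\nu$ is $\sigma$-invariant. Fix $N=2m+8$.

There is $p\in\cM$ such that $h_p$ has nonzero derivative along $\Upsilon$ at a given point of $z(\cO_1)$. This is because the forms $dh_p$ have no common zero, and in Case B their components normal to $\Upsilon$ vanish. So we can choose $q\in\cO_1$ with $h_p(z(q))/\pi$ irrational. Put $E=e^{2ih_p}$ and $z=z(q)$. The numbers $E(z)^k$, $k\in\Z$, are distinct. By Lemma \ref{good} a), there is an integer $k_0$ such that
$$
E(z)\notin\R,\qquad(q,e^{ikh_p(z)})\ \text{is good for}\ k_0\le k\le k_0+N+1 .
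$$
These conditions are open in $q$ and invariant under positive scaling of $q$. So we can arrange that they hold, together with \eqref{order}, for some $q\in\cO\cap\cM$.

Let $n\to\infty$ through integers such that $e^{inh_q(z)}\to1$. By Lemma \ref{good} b), for large $n$, relation \eqref{fourier} applies to $nq+kp$ for each of the above values of $k$. Taking differences of order $N$ in $k$, we get
\begin{equation}\label{osc}
\re\int_De^{2inh_q}E^k(1-E)^N\,\tilde\nu=0,\qquad k=k_0,\ k_0+1 .
\end{equation}

Let $\delta$ be the distance to $\bd D$. As $F$ and $G$ are bounded, the Cauchy estimates show that the derivatives of order $j$ of the density of $\tilde\nu$ are $O(\delta^{-2-j})$. The function $1-E$ is smooth on $D$ and vanishes on $\bd D$. Therefore the amplitude in \eqref{osc}, extended by zero, is of class $C^{N-3}$, and its derivatives up to this order vanish on $\bd D$.

The phase $h_q$ extends smoothly beyond $D$, and its critical points in $D$ are nondegenerate. They are $z$ and some points of $\bd D$. We apply the stationary phase expansion [Ho, Theorems 7.7.1 and 7.7.5]. Everything outside a neighborhood of $z$ contributes $O(n^{-m-2})$.

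Near $z$, choose coordinates in which $h_q=h_q(z)\pm(x^2-y^2)$. In Case B we can also require $\sigma(x,y)=(x,-y)$, by the equivariant Morse lemma. The term of order $n^{-1-j}$ in the expansion is a nonzero multiple of $(\bd_x^2-\bd_y^2)^j$ applied to the amplitude at the origin. By \eqref{order}, the first nonzero term is the one with $j=m$. So the integral in \eqref{osc} equals
$$
n^{-m-1}\big(C\,E(z)^k+o(1)\big),
$$
with $C\ne0$ independent of $k$. Hence $C\,E(z)^k$ is purely imaginary for two consecutive values of $k$. This contradicts $E(z)\notin\R$.
\end{proof}

\subsection{End of the proof}

In Case A we have proved that $\mu'=\mu$.

In Case B, take a holomorphic coordinate near a point of $\Upsilon$ in which $\sigma$ is complex conjugation. Let $f_1$ and $f_2$ be the densities of $\mu$ and $\mu'$ in this coordinate. Proposition \ref{vanish} reads
$$
f_1+f_1\circ\sigma=f_2+f_2\circ\sigma .
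$$
In particular the harmonic function $\log(f_2/f_1)$ vanishes on the real axis. By the reflection principle it is odd under $\sigma$, that is,
$$
f_1\cdot(f_1\circ\sigma)=f_2\cdot(f_2\circ\sigma).
$$
The two identities give $(f_2-f_1)(f_2-f_1\circ\sigma)=0$. By analyticity, either $\mu'=\mu$ or $\mu'=\sigma^*\mu$ on all of $D^\circ$.

If $\mu'=\mu$, then $|G'|=|F'|$, so $G=e^{i\vartheta}F+c$ for constants $\vartheta\in\R$ and $c\in\C$. If $\mu'=\sigma^*\mu$, the same holds with $F$ replaced by the holomorphic function $\overline{F\circ\sigma}$. In both cases an isometry of the plane maps $\Omega$ onto $\Omega'$. It respects the numbering, because $\sigma$ preserves each $\Gamma_j$. \qed

\section{Appendix: proof of Lemma \ref{multiple}}

Let $z\in\bd D$ be a zero of $\omega_q$ of order $m$, and put $r=r(z)$. Choose a coordinate $\zeta$ centered at $z$, in which $D$ is the upper half-plane and
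$$
w_q=w_q(z)\pm\zeta^{m+1}.
$$
Passing to a subsequence, we can assume that $p_n-\tau_nq$ converges. Write $T_{p_n}\beta_n=e^{w_{p_n}(z)}dU_n$ with $U_n\in\cN(a_n+p_n)$. By \eqref{local},
$$
U_n(\zeta)=U_n(0)+I_n(\zeta)+\varepsilon I_n(\bar\zeta),\qquad
I_n(\zeta)=\int_0^\zeta e^{\pm\tau_ns^{m+1}}\psi_n(s)\,ds .
$$
Here the holomorphic functions $\psi_n$ converge near $0$ to a function $\psi$, which is the coefficient of $\hat\beta$ times a function without zeros. We must show that $\psi$ vanishes at $0$ to order at least $r$.

On the rays $\arg\zeta=k\pi/(m+1)$, $0\le k\le m+1$, the function $\pm\zeta^{m+1}$ is real, with alternating signs. Consider the rays on which it is negative. By the definition of $r$:

\begin{itemize}
\item in the Neumann case, there are $r+1$ of them with angles $\alpha_j\in[0,\pi]$;
\item in the Dirichlet case, there are $r$ of them with angles $\alpha_j\in(0,\pi)$.
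\end{itemize}

Fix a small $s_0>0$. By Lemma \ref{descent}, $U_n(s_0e^{i\alpha_j})$ is exponentially small in $\tau_n$. Put $\eta_n=\tau_n^{-1/(m+1)}$. For $\alpha=\pm\alpha_j$, the Taylor expansion of $\psi_n$ gives
$$
I_n(s_0e^{i\alpha})=\sum_{k=1}^rx_{k,n}e^{ik\alpha}+O(\eta_n^{r+1}),\qquad
x_{k,n}=C_k\,\eta_n^k\,\psi_n^{(k-1)}(0),
$$
where the constants $C_k>0$ depend only on $k$ and $m$. In the Neumann case we obtain
$$
U_n(0)+2\sum_{k=1}^rx_{k,n}\cos k\alpha_j=O(\eta_n^{r+1})\quad\text{for all }j .
$$
In the Dirichlet case $U_n(0)=0$, and we obtain
$$
\sum_{k=1}^rx_{k,n}\sin k\alpha_j=O(\eta_n^{r+1})\quad\text{for all }j .
$$
The square matrices $(\cos k\alpha_j)_{0\le k\le r}$ and $(\sin k\alpha_j)_{1\le k\le r}$ are invertible. Indeed $\cos k\alpha$ and $\sin(k+1)\alpha/\sin\alpha$ are polynomials of degree exactly $k$ in $\cos\alpha$, and the numbers $\cos\alpha_j$ are distinct. So $x_{k,n}=O(\eta_n^{r+1})$, which gives $\psi_n^{(k-1)}(0)\to0$ for $1\le k\le r$. \qed

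\end{document}
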